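\documentclass[11pt]{amsart}

\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{enumerate}
\usepackage{esint}
\usepackage[colorlinks=true, linkcolor=red, citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\V}{V^{s,p}}
\DeclareMathOperator{\Tail}{Tail}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{esssup}

\title[Sharp boundary estimates for nonlocal Dirichlet problems]{Sharp boundary estimates for nonlocal Dirichlet problems in arbitrary open sets}
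\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider equations of fractional $p$-Laplace type with measurable kernels in arbitrary open sets, for all $0<s<1<p<\infty$. We prove that the capacitary decay estimate of Kim, Lee, and Weidner can be reversed. As a consequence, a boundary point is H\"older regular if and only if its Wiener integral grows logarithmically, which is false for second-order equations. We also obtain a modulus of continuity with no loss in the exponent. It contains a boundary Harnack inequality whose constant does not depend on the open set.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the boundary behavior of solutions for the operators
\begin{equation*}
\cL u(x)=2\,\mathrm{p.v.}\int_{\R^n}|u(x)-u(y)|^{p-2}(u(x)-u(y))k(x,y)\d y,
\end{equation*}
where $n\ge1$, $0<s<1<p<\infty$, and $k$ is measurable and symmetric with
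\begin{equation*}
\Lambda^{-1}|x-y|^{-n-sp}\le k(x,y)\le\Lambda|x-y|^{-n-sp}.
\end{equation*}
For an open set $\Omega\subsetneq\R^n$, a point $x_0\in\partial\Omega$, and $R>0$, we look at the problem
\begin{equation}\label{eq-DP}
\cL u=0\quad\text{in }\Omega\cap B_R(x_0),\qquad u=g\quad\text{in }B_R(x_0)\setminus\Omega.
\end{equation}
The size of the complement near a point $x\in\R^n$ is recorded by
\begin{equation*}
\Theta_x(r)\coloneqq\left(\frac{\mathrm{cap}_{s,p}(\overline{B_r(x)}\setminus\Omega,B_{2r}(x))}{r^{n-sp}}\right)^{\frac1{p-1}}
\quad\text{and}\quad
\cW_x(r,R)\coloneqq\int_r^R\Theta_x(\rho)\frac{\mathrm{d}\rho}{\rho}.
\end{equation*}

By the Wiener criterion \cite{KLL23,Bjo24}, the point $x_0$ is regular exactly when $\cW_{x_0}(0,1)=\infty$. Kim, Lee, and Weidner \cite{KLW26} made the sufficiency quantitative: solutions with $g=0$ decay at least like $\exp(-c\cW_{x_0}(r,R))$. They also showed that the capacity density condition $\inf_{r\le R}\Theta_{x_0}(r)>0$ characterizes a \emph{scale-invariant} H\"older estimate in which $u$ and $g$ have the same small exponent; see \cite{Aik02,Li25} for the Laplacian and the fractional Laplacian. Two questions remain:
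\begin{itemize}
\item[(i)] At which boundary points are solutions H\"older continuous with \emph{some} exponent, when no uniformity across scales is required?
\item[(ii)] Is the capacitary decay rate attained, and what is the exact modulus of continuity?
\end{itemize}

Our first result answers (i). We say that $u$ has \emph{exterior modulus} $\omega$ at $x_0$ if, for a number denoted by $g(x_0)$, we have $|u-g(x_0)|\le\omega(\rho)$ weakly on $B_\rho(x_0)\setminus\Omega$ for all $0<\rho\le R$. Weak inequalities and the spaces $\V$ are defined in Section~\ref{sec-prelim}.

\begin{theorem}[H\"older regular points]\label{thm-holder}
For $x_0\in\partial\Omega$, the following are equivalent:
\begin{enumerate}[\upshape(a)]
\item we have
\begin{equation}\label{eq-Mazya}
\liminf_{r\to0}\frac{\cW_{x_0}(r,1)}{\log(1/r)}>0;
\end{equation}
\item for every $\alpha>0$ there is $\beta>0$ such that, for all $R>0$ and $L\ge0$, every weak solution $u\in\V(\Omega\cap B_R(x_0))$ with exterior modulus $L\rho^\alpha$ at $x_0$ satisfies
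\begin{equation*}
\esssup_{\Omega\cap B_r(x_0)}|u-g(x_0)|=O(r^\beta)\quad\text{as }r\to0;
\end{equation*}
\item for some $R,\beta>0$ there is a weak supersolution $u\in\V(\Omega\cap B_R(x_0))$, nonnegative and not a.e.\ zero in $\R^n$, such that $\esssup_{\Omega\cap B_r(x_0)}u=O(r^\beta)$ as $r\to0$.
\end{enumerate}
\end{theorem}

In particular, H\"older regularity of a point does not depend on the kernel. For $sp\le n$, condition \eqref{eq-Mazya} is strictly weaker than the capacity density condition (Example~\ref{ex-noCDC}). There is also a global version.

\begin{corollary}\label{cor-global}
Let $\Omega$ be bounded and $d(x)=\dist(x,\R^n\setminus\Omega)$. The following are equivalent:
\begin{enumerate}[\upshape(a)]
\item there are $\theta,C_1>0$ such that $\cW_x(0,1)\ge\theta\log(1/d(x))-C_1$ for all $x\in\Omega$;
\item whenever $g\in\V(\Omega)$ is bounded and H\"older continuous in $\R^n$, so is the weak solution $u$ in $\Omega$ with $u-g\in\V_0(\Omega)$, taken continuous in $\Omega$ and equal to $g$ elsewhere.
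\end{enumerate}
\end{corollary}

For second-order equations, \eqref{eq-Mazya} is Maz'ya's sufficient condition for H\"older regularity; see \cite{Maz18}. It is not necessary there (Example~\ref{ex-local}). Wiener-type characterizations for the Green function of the Laplacian were obtained under additional geometric assumptions, such as a cone condition, by Carleson and Totik \cite{CT04} and To\'okos \cite{Too06}. In the nonlocal case, sufficiency follows from \cite{KLW26}. Necessity is a consequence of our second result, for which we set
\begin{equation*}
\cM(f;x_0,r)\coloneqq\left(r^{sp}\int_{\R^n}\frac{|f(y)|^{p-1}}{(r+|y-x_0|)^{n+sp}}\d y\right)^{\frac1{p-1}},\qquad
\gamma\coloneqq\frac{sp}{p-1},\qquad q\coloneqq\min\{1,p-1\}.
\end{equation*}
Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$, $s$, $p$, and $\Lambda$.

\begin{theorem}[Two-sided Wiener estimate]\label{thm-wiener}
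Let $x_0\in\overline\Omega$, $D=\Omega\cap B_R(x_0)$, and $u\in\V(D)$. Let $x\in\Omega\cap B_{R/2}(x_0)$ be a Lebesgue point of $u$.
\begin{enumerate}[\upshape(a)]
\item If $\cL u\ge0$ in $D$ and $u\ge0$ in $\R^n$, then
\begin{equation*}
u(x)\ge c\,\cM(u;x_0,R)\exp(-C\cW_x(0,R)).
\end{equation*}
\item If $\cL u\le0$ in $D$ and $u\le0$ weakly on $B_R(x_0)\setminus\Omega$, then
\begin{equation*}
u(x)\le C\cM(u_+;x_0,R)\exp(-c\cW_x(0,R)).
\end{equation*}
\end{enumerate}
\end{theorem}

Part (b) is essentially the estimate of \cite{KLW26}, from which we deduce it. Part (a) is a Hopf lemma for arbitrary open sets. To our knowledge it is new even for the fractional Laplacian.

Theorem~\ref{thm-wiener} determines the rate of decay up to a constant factor in the exponent. To remove this loss, we use the \emph{torsion function} $\tau\in\V_0(D)$, which solves $\cL\tau=1$ in $D=\Omega\cap B_R(x_0)$, and its \emph{profile}
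\begin{equation*}
a(r)\coloneqq r^\gamma+\cM(\tau;x_0,r).
\end{equation*}
We will see that $\tau\le Ca(r)$ in $B_r(x_0)$ and that, for $x_0\in\partial\Omega$ and $0<r\le\rho\le R$,
\begin{equation}\label{eq-profile}
c\exp(-C\cW_{x_0}(r,\rho))\le\frac{a(r)}{a(\rho)}\le C\exp(-c\cW_{x_0}(r,\rho)).
\end{equation}

\begin{theorem}[Sharp modulus of continuity]\label{thm-main}
Let $x_0\in\overline\Omega$, $D=\Omega\cap B_R(x_0)$, and $r_j=4^{-j}R$.
\begin{enumerate}[\upshape(a)]
\item Let $F\ge0$ and $l_0\ge l_1\ge\dots\ge0$. Suppose that $u\in\V(D)$ satisfies $\cL u\le F$ in $D$ and $u\le l_j$ weakly on $B_{r_j}(x_0)\setminus\Omega$ for all $j\ge0$. Then, for every $j\ge0$ and a.e.\ in $B_{r_{j+1}}(x_0)$,
\begin{equation}\label{eq-main}
u\le l_j+C\left[\left(\frac{\cM(u_+;x_0,R)}{R^\gamma}+F^{\frac1{p-1}}\right)^q+\sum_{i=1}^j\left(\frac{l_{i-1}-l_i}{a(r_i)}\right)^q\right]^{1/q}\tau.
\end{equation}
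\item Let $sp<n$, let $\omega\ge0$ be nondecreasing, and suppose that $g(y)=\omega(\min\{|y-x_0|,R\})$ belongs to $\V(D)$. The weak solution in $D$ with $u-g\in\V_0(D)$ satisfies
\begin{equation*}
u\ge c\,\frac{\omega(\rho)}{a(\rho)}\,\tau\quad\text{a.e.\ in }B_{\rho/4}(x_0),\quad\text{for every }0<\rho\le R.
\end{equation*}
\end{enumerate}
\end{theorem}

For a solution with a nondecreasing exterior modulus $\omega$, one applies (a) to $\pm(u-g(x_0))$ with $l_j=\omega(r_j)$. Thus $a(r)/a(\rho)$ takes over the role of the factor $\exp(-c\cW_{x_0}(r,\rho))$ in \cite[Theorem~1.4]{KLW26}. For the solution in (b), the coefficients of $\tau$ in the upper and lower bounds differ at most by a factor $C(j+1)^{1/q}$. They are comparable if $\omega(r_i)/a(r_i)$ increases or decreases geometrically. For H\"older data we obtain \cite[Theorem~1.2]{KLW26} with the actual decay exponent of the profile in place of an unspecified small one, and with the power $1/q$ of the logarithm in the critical case.

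\begin{corollary}\label{cor-exponent}
Suppose that $a(r)\le K(r/\rho)^\beta a(\rho)$ for $0<r\le\rho\le R$, and let $u\in\V(D)$ be a weak solution with exterior modulus $L\rho^\alpha$ at $x_0$. Then, for $0<r\le R/4$,
\begin{equation*}
\esssup_{\Omega\cap B_r(x_0)}|u-g(x_0)|\le C\big(LR^\alpha+\cM(u-g(x_0);x_0,R)\big)
\begin{cases}
(r/R)^\alpha&\text{if }\alpha<\beta,\\
(r/R)^\beta\log^{1/q}(R/r)&\text{if }\alpha=\beta,\\
(r/R)^\beta&\text{if }\alpha>\beta,
\end{cases}
\end{equation*}
where $C$ depends also on $K$, $\alpha$, and $\beta$.
\end{corollary}

For vanishing data, the bound \eqref{eq-main} is attained by every nonnegative solution.

\begin{corollary}[Boundary Harnack inequality]\label{cor-BHP}
Let $x_0\in\overline\Omega$ and $D=\Omega\cap B_R(x_0)$. If $u\in\V(D)$ is a weak solution in $D$, nonnegative in $\R^n$ and weakly zero on $B_R(x_0)\setminus\Omega$, then
\begin{equation*}
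c\,\frac{\cM(u;x_0,R)}{R^\gamma}\,\tau\le u\le C\,\frac{\cM(u;x_0,R)}{R^\gamma}\,\tau\quad\text{a.e.\ in }B_{R/4}(x_0).
\end{equation*}
Hence any two such solutions with $\cM(\,\cdot\,;x_0,R)=1$ are comparable in $B_{R/4}(x_0)$.
\end{corollary}

For $p=2$, comparison with the torsion function in arbitrary open sets goes back to Bogdan, Kulczycki, and Kwa\'snicki \cite{BKK08}; see \cite{BKK15,RS19} for other operators and Cao and Chen \cite{CC24} for measurable symmetric kernels. For $p\ne2$, the closest result is due to Nystr\"om \cite{Nys26}. He treats the fractional $p$-Laplacian with $2\le p<2/(1-s)$ in sufficiently flat Reifenberg domains, where he also proves that quotients of solutions are H\"older continuous. Earlier, \cite{IMS20} dealt with $C^{1,1}$ domains, and \cite{Ata23} gave a global comparison with constants depending on the domain. Corollary~\ref{cor-BHP} removes the restrictions on $p$, the kernel, and the set from the comparison estimate.

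\begin{remark}
We make no claim about the continuity of quotients. The exponent $q$ in \eqref{eq-main} is optimal for $p\le2$ (Remark~\ref{rem-q}), but we do not know whether it is optimal for $p>2$.
\end{remark}

The proof of Theorem~\ref{thm-main} rests on a localized comparison principle (Proposition~\ref{prop-comp}). Long-range interactions act on $(u-m\tau)_+$ as an absorption term, which forces this function to vanish in a smaller ball. This is in the spirit of energy methods for dead cores \cite{ADS02}. A related De Giorgi iteration for the excess of one solution over another appears in Hara's work on the local $p$-Laplacian in uniform domains \cite{Har26}. For Theorem~\ref{thm-wiener}(a), we cut the range of scales into blocks with small Wiener integral. On each block we run a version of the iteration of Kilpel\"ainen and Mal\'y \cite{KM94}, whose nonlocal forms were developed in \cite{KMS15,KLL23}.

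The paper is organized as follows. Section~\ref{sec-prelim} fixes notation and collects known estimates. Section~\ref{sec-comp} contains the localized comparison principle, and Section~\ref{sec-modulus} the proofs of Theorem~\ref{thm-main} and its corollaries. Theorem~\ref{thm-wiener} and \eqref{eq-profile} are proved in Section~\ref{sec-wiener}. In Section~\ref{sec-holder} we prove Theorem~\ref{thm-holder} and Corollary~\ref{cor-global} and give examples.

\section{Preliminaries}\label{sec-prelim}

We write $A\lesssim B$ for $A\le CB$, and $A\eqsim B$ if also $B\lesssim A$. The class of kernels is invariant under translations and dilations, and we omit the center from the notation when it is the origin. Pointwise relations between measurable functions hold almost everywhere. By a Lebesgue point of $u$ we mean a point where $\fint_{B_r(x)}|u-u(x)|^p\to0$. We abbreviate
\begin{equation*}
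\delta f=f(x)-f(y),\qquad J(t)=|t|^{p-2}t,\qquad [f]^p=\iint_{\R^n\times\R^n}\frac{|\delta f|^p}{|x-y|^{n+sp}}\d x\d y,
\end{equation*}
and $\mathrm{d}\nu=k(x,y)\d x\d y$.

\subsection{Weak solutions}
Let $D$ be bounded, open, and nonempty. The space $\V(D)$ consists of the measurable $u\colon\R^n\to\R$ with $u\in L^p(D)$ and $\iint_{D\times\R^n}|\delta u|^p\d\nu<\infty$, and $\V_0(D)$ is the closure of $C_c^\infty(D)$ in it. The space $\V(D)$ is stable under Lipschitz compositions, products of bounded elements, and multiplication by Lipschitz cutoffs. Its elements have finite $\cM$. Moreover, by \cite[Corollary~2.9]{BBK24},
\begin{equation}\label{eq-dom}
f\in\V(D)\quad\text{and}\quad 0\le f\le f_1\in\V_0(D)\quad\Longrightarrow\quad f\in\V_0(D).
\end{equation}
All test functions below are admissible by \eqref{eq-dom}. We fix $\chi>1$ for which the Sobolev inequality $\|f\|_{L^{p\chi}}\lesssim[f]$ holds on $\V_0(B_2)$.

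For $u\in\V(D)$ and $F\in\R$, we write $\cL u\le F$ in $D$ if
\begin{equation*}
\cE(u,\varphi)\coloneqq\iint_{\R^n\times\R^n}J(\delta u)\,\delta\varphi\d\nu\le F\int\varphi\d x\quad\text{for all nonnegative }\varphi\in\V_0(D),
\end{equation*}
and similarly for $\cL u\ge F$ and $\cL u=F$. Weak subsolutions, supersolutions, and solutions correspond to $F=0$. We use freely the solvability of the Dirichlet problem, the comparison principle, and the interior H\"older estimate of \cite{DCKP16}.

\begin{definition}
Let $B$ be a ball and $u\in\V(\Omega\cap B)$. We say that $u\le l$ \emph{weakly on} $B\setminus\Omega$ if $\eta(u-l)_+\in\V_0(\Omega\cap B)$ for every nonnegative Lipschitz function $\eta$ with compact support in $B$. Lower bounds and equalities are defined accordingly.
\end{definition}

This property passes to smaller balls. Suppose that $u$ solves \eqref{eq-DP} in the sense of \cite{KLW26}, with $g$ continuous in $B_R(x_0)$. Then $\eta|u-g|\in\V_0(\Omega\cap B_R(x_0))$ by \cite[Lemma~3.7]{KLW26}. It follows from \eqref{eq-dom} that $u$ has the exterior modulus $\omega(\rho)=\sup_{B_\rho(x_0)\setminus\Omega}|g-g(x_0)|$.

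We record some elementary inequalities. For $\xi\in\R$ and $b>0$,
\begin{equation}\label{eq-J}
J(\xi+b)-J(\xi)\eqsim(|\xi|+b)^{p-2}b\le b^q(|\xi|+b)^{p-1-q}.
\end{equation}
Comparing integrands shows that
\begin{equation}\label{eq-pos}
\cE(u_+,\varphi)\le\cE(u,\varphi)\quad\text{if }\varphi\ge0\text{ vanishes on }\{u\le0\}.
\end{equation}
Let $\zeta\ge0$ and $Z=\max\{\zeta(x),\zeta(y)\}$. If $0\le G\le2$ and $\delta G\ge0$, then
\begin{equation}\label{eq-product}
\delta(\zeta^pG)\ge Z^p\delta G-2pZ^{p-1}|\delta\zeta|.
\end{equation}
By Young's inequality, every $v$ with $0\le v\le1$ therefore satisfies
\begin{equation}\label{eq-cacc}
J(\delta v)\,\delta(\zeta^pv)\ge\tfrac12Z^p|\delta v|^p-C|\delta\zeta|^p.
\end{equation}

The tail is $\Tail(f;x_0,r)^{p-1}=r^{sp}\int_{\R^n\setminus B_r(x_0)}|f(y)|^{p-1}|y-x_0|^{-n-sp}\d y$, so that
\begin{equation*}
\cM(f;r)^{p-1}\eqsim\fint_{B_r}|f|^{p-1}\d y+\Tail(f;r)^{p-1}.
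\end{equation*}
Moving the center by at most $r$ changes $\cM(f;r)$ by a bounded factor, and
\begin{equation}\label{eq-M}
(r/\rho)^\gamma\cM(f;\rho)\le\cM(f;r)\le(\rho/r)^{n/(p-1)}\cM(f;\rho)\quad\text{for }r\le\rho.
\end{equation}

\subsection{Capacity}
For a compact subset $E$ of a ball $B$, $\mathrm{cap}_{s,p}(E,B)$ is the infimum of $[\psi]^p$ over $\psi\in C_c^\infty(B)$ with $\psi\ge1$ on $E$. Using cutoffs and the Poincar\'e inequality, we get $\Theta_x\le\Theta_*=\Theta_*(n,s,p)$ and
\begin{equation}\label{eq-Theta}
\Theta_x(r)\lesssim\Theta_{x'}(r')\quad\text{if }B_r(x)\subset B_{r'}(x')\text{ and }r'\le2r.
\end{equation}
In particular, $\Theta_x(r)\lesssim\cW_x(r,2r)$ and $\cW_x(r,\rho)\le\Theta_*\log(\rho/r)$.

Given $d>\Theta_0(1)$, truncating an admissible function gives a Lipschitz function $\psi$ with compact support in $B_2$ such that
\begin{equation}\label{eq-psi}
0\le\psi\le1,\qquad\psi=1\text{ near }\overline{B_1}\setminus\Omega,\qquad[\psi]^p\le2^pd^{p-1}.
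\end{equation}

\subsection{Known estimates and the torsion function}

\begin{lemma}[Local boundedness]\label{lem-bdd}
Let $F\ge0$. If $u\in\V(\Omega\cap B_r)$ satisfies $\cL u\le F$ in $\Omega\cap B_r$ and $u\le0$ weakly on $B_r\setminus\Omega$, then
\begin{equation*}
\esssup_{B_{r/2}}u_+\lesssim\cM(u_+;r)+F^{1/(p-1)}r^\gamma.
\end{equation*}
\end{lemma}

\begin{proof}
Let $r=1$. For every ball $B_t(x)\subset B_1$ we have the standard estimate
\begin{equation}\label{eq-DG}
\esssup_{B_{t/2}(x)}u_+\lesssim\Big(\fint_{B_t(x)}u_+^p\Big)^{1/p}+\Tail(u_+;x,t/2)+F^{1/(p-1)}t^\gamma;
\end{equation}
see \cite[Theorem~1.1]{DCKP16}, \cite{Coz17}, and \cite[Theorem~3.5]{KLW26}. Indeed, the De Giorgi iteration in \cite{DCKP16} tests only with $\eta^p(u-l)_+$ for $l\ge0$, which is admissible here. The additional term $F\int\eta^p(u-l)_+$ has the same form as the tail term.

Let $H=\cM(u_+;1)+F^{1/(p-1)}$ and $S=\esssup_{B_{3/4}}(3/4-|x|)^{n/(p-1)}u_+(x)$, which is finite by \eqref{eq-DG}. Taking $t=(3/4-|x|)/2$ in \eqref{eq-DG} yields $S\lesssim S^{1/p}H^{1-1/p}+H$. Hence $S\lesssim H$.
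\end{proof}

The following is the case $g=0$ of \cite[Corollary~1.5]{KLW26}.

\begin{theorem}[Kim--Lee--Weidner]\label{thm-KLW}
Let $x_0\in\partial\Omega$, $D=\Omega\cap B_R(x_0)$, and $\psi_0\in C_c^\infty(\R^n\setminus\overline{B_R(x_0)})$. The weak solution $h$ in $D$ with $h-\psi_0\in\V_0(D)$ satisfies, for $0<r<R/4$,
\begin{equation*}
\esssup_{\Omega\cap B_r(x_0)}|h|\lesssim\big(R^{-n/p}\|h\|_{L^p(D)}+\Tail(h;x_0,R)\big)\exp(-c\cW_{x_0}(4r,R)).
\end{equation*}
\end{theorem}

\begin{lemma}\label{lem-torsion}
Let $x_0=0\in\overline\Omega$, and let $\tau$ and $a$ be as in the introduction. For $0<r\le\rho\le R$:
\begin{enumerate}[\upshape(a)]
\item $0\le\tau\lesssim R^\gamma$ in $\R^n$, $a(R)\eqsim R^\gamma$, and $\tau\lesssim a(r)$ in $B_r$;
\item $(r/\rho)^\gamma a(\rho)\le a(r)\lesssim a(\rho)$;
\item $r^{-sp}a(r)^{p-1}\lesssim1+\int_{\R^n\setminus B_r}\tau^{p-1}|y|^{-n-sp}\d y$.
\end{enumerate}
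\end{lemma}

\begin{proof}
Let $R=1$. Testing with $\tau$ gives $\|\tau\|_{L^p}\lesssim1$. Now (a) follows from Lemma~\ref{lem-bdd} in $B_{2r}$, with $D$ in place of $\Omega$. The first inequality in (b) comes from \eqref{eq-M}. For the second, split the integral defining $\cM(\tau;r)$ at $|y|=\rho$ and use (a).

For (c), let $N(\rho)=1+\int\tau^{p-1}(\rho+|y|)^{-n-sp}\d y\eqsim\rho^{-sp}a(\rho)^{p-1}$. By (a), the ball $B_{\sigma\rho}$ contributes at most $C\sigma^nN(\rho)\le N(\rho)/2$ to this integral, for a small constant $\sigma$. Since $N(\sigma\rho)\le\sigma^{-n-sp}N(\rho)$, this proves (c) for $r=\sigma\rho\le\sigma$. For $r>\sigma$, the left-hand side of (c) is bounded.
\end{proof}

\section{A localized comparison principle}\label{sec-comp}

The next result compares two functions in a ball without assuming that they are ordered outside it.

\begin{proposition}\label{prop-comp}
There is $C_*=C_*(n,s,p,\Lambda)$ with the following property. Let $B=B_r$ meet $\Omega$, and let $u,v\in\V(\Omega\cap B)$ satisfy $\cL u\le F$ and $\cL v\ge F'\ge0$ in $\Omega\cap B$. Assume that $v\ge0$ in $\R^n$, that $u-v\le0$ weakly on $B\setminus\Omega$, and that
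\begin{equation*}
v\le K\quad\text{and}\quad u-v\le\lambda\quad\text{in }B,\qquad\text{where }0<\lambda\le K.
\end{equation*}
If
\begin{equation*}
\Gamma(x)\coloneqq F'-F+2\int_{\R^n\setminus B}\big(J(\delta u)-J(\delta v)\big)k(x,y)\d y\ge C_*r^{-sp}K^{p-1-q}\lambda^q
\end{equation*}
for a.e.\ $x\in B_{3r/4}\cap\{u>v\}$, then $u\le v$ in $B_{r/2}$.
\end{proposition}

The proof combines an algebraic inequality with an iteration lemma. For $w\ge0$ we set
\begin{equation*}
P_w(x,y)\coloneqq\min\{w(x)w(y)^q,\,w(y)w(x)^q\}.
\end{equation*}

\begin{lemma}\label{lem-algebra}
Let $v$, $w$, and $\eta$ take values in $[0,1]$, and let $\varphi_1=\eta^pw$ and $\varphi_2=(2-v)\eta^pw^2$. There are $\theta\in[0,1]$ and $C$, depending only on $p$, such that
\begin{equation*}
\big(J(\delta v+\delta w)-J(\delta v)\big)\delta\varphi_1-\theta J(\delta v)\delta\varphi_2\ge-C|\delta\eta|^pP_w.
\end{equation*}
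\end{lemma}

\begin{proof}
By symmetry we may assume that $b\coloneqq\delta w\ge0$. Put $\mu=w(y)$, $\xi=\delta v$, $X=\eta(x)$, $e=|\delta\eta|$, and $G=J(\xi+b)-J(\xi)$. Then $P_w=w(x)^q\mu\ge\mu^{1+q}$, and $0\le G\lesssim b^q\le w(x)^q$ by \eqref{eq-J}. Since $\delta\varphi_1=X^pb+\mu\,\delta(\eta^p)$ and $|\delta(\eta^p)|\lesssim X^{p-1}e+e^p$, we have
\begin{equation*}
G\,\delta\varphi_1\ge X^pGb-T-Ce^pP_w,\qquad\text{where }T\coloneqq C_1GX^{p-1}\mu e.
\end{equation*}
If $2C_1\mu e\le Xb$, then $T\le X^pGb/2$. Otherwise $Xb\lesssim\mu e$. In that case, for $p\le2$,
\begin{equation*}
T\lesssim(Xb)^{p-1}\mu e\lesssim(\mu e)^p\le e^pP_w.
\end{equation*}
So the lemma holds with $\theta=0$ when $p\le2$.

Let $p>2$. If $Xb\lesssim\mu e$, then \eqref{eq-J} gives $T\lesssim(X|\xi|+\mu e)^{p-2}\mu^2e^2$. By Young's inequality we conclude that, in both cases and for every $\kappa>0$,
\begin{equation}\label{eq-alg1}
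G\,\delta\varphi_1\ge\tfrac12X^pGb-\kappa X^p|\xi|^p\mu^2-C_\kappa e^pP_w.
\end{equation}
Next, $\delta\varphi_2=-\xi X^pw(x)^2+(2-v(y))\,\delta(\eta^pw^2)$ and $|\delta(\eta^pw^2)|\lesssim X^pw(x)b+\mu^2(X^{p-1}e+e^p)$. Using Young's inequality, $|\xi|\le1$, and $|\xi|^{p-2}b\lesssim G$, we obtain
\begin{equation}\label{eq-alg2}
\begin{aligned}
J(\xi)\delta\varphi_2&\le-X^p|\xi|^pw(x)^2+C|\xi|^{p-1}\big(X^pw(x)b+\mu^2X^{p-1}e+\mu^2e^p\big)\\
&\le-\tfrac12X^p|\xi|^pw(x)^2+C_2X^pGb+Ce^pP_w,
\end{aligned}
\end{equation}
where $C_2\ge1$. Subtract $\theta=1/(2C_2)$ times \eqref{eq-alg2} from \eqref{eq-alg1}, and take $\kappa=\theta/2$.
\end{proof}

\begin{lemma}\label{lem-deadcore}
There is $C_1=C_1(n,s,p)$ with the following property. Suppose that $w\colon B_1\to[0,1]$ is measurable and
\begin{equation}\label{eq-absorb}
C_1\int\eta^pw\d x\le\iint_{B_1\times B_1}\frac{|\delta\eta|^pP_w}{|x-y|^{n+sp}}\d x\d y
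\end{equation}
for all Lipschitz $\eta$ with $0\le\eta\le1$ and support in $B_{3/4}$. Then $w=0$ in $B_{1/2}$.
\end{lemma}

\begin{proof}
Let $\rho_j=1/2+2^{-j-2}$ and $Y_j=\int_{B_{\rho_j}}w$. Choose $t>1/q$ so large that $|z|^{p-sp-n}\in L^{t'}(B_2)$, which is possible because $s<1$. Put $b=2^{(n+p+1)t}$. We show by induction that $Y_j\le|B_1|b^{-j}$. This is clear for $j=0$; assume it up to the index $j$.

Let $\eta$ equal $1$ in $B_{\rho_{j+1}}$, vanish outside $B_{(\rho_j+\rho_{j+1})/2}$, and have Lipschitz constant $\lesssim2^j$. By H\"older's inequality and $w^{qt}\le w$, the pairs in $B_{\rho_j}\times B_{\rho_j}$ contribute to the right-hand side of \eqref{eq-absorb} at most
\begin{equation*}
C2^{jp}\int_{B_{\rho_j}}w(x)\int_{B_{\rho_j}}\frac{w(y)^q}{|x-y|^{n-p+sp}}\d y\d x\lesssim2^{jp}Y_j^{1+1/t}\lesssim Y_j.
\end{equation*}
For $i<j$, the annulus $B_{\rho_i}\setminus B_{\rho_{i+1}}$ has distance $\gtrsim2^{-i}$ from the support of $\eta$, and $B_1\setminus B_{\rho_0}$ has distance $\gtrsim1$. So the remaining pairs contribute at most
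\begin{equation*}
2\int\eta(x)^pw(x)\int_{B_1\setminus B_{\rho_j}}\frac{w(y)^q}{|x-y|^{n+sp}}\d y\d x\lesssim\Big(1+\sum_{i<j}2^{i(n+sp)}Y_i^q\Big)\int\eta^pw\lesssim\int\eta^pw.
\end{equation*}
Thus $(C_1-C)Y_{j+1}\le CY_j$, and $Y_{j+1}\le Y_j/b$ if $C_1$ is large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-comp}]
By scaling, let $r=K=1$. Put $w=(u-v)_+$, take $\eta$ as in Lemma~\ref{lem-deadcore}, and let $\varphi_1,\varphi_2$ be as in Lemma~\ref{lem-algebra}, extended by zero outside $B$. Both belong to $\V_0(\Omega\cap B)$. The inequality $\cE(u,\varphi_1)-\cE(v,\varphi_1)\le(F-F')\int\varphi_1$ reads
\begin{equation*}
\iint_{B\times B}\big(J(\delta u)-J(\delta v)\big)\delta\varphi_1\d\nu\le-\int\Gamma\varphi_1\le-C_*\lambda^q\int\varphi_1.
\end{equation*}
Replacing $\delta u$ by $\delta v+\delta w$ does not increase the integrand on the left. Indeed, nothing changes if $w(x)$ and $w(y)$ are both positive or both zero. If $w(x)>0=w(y)$, then $\delta u\ge\delta v+\delta w$ and $\delta\varphi_1\ge0$.

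Next, $\cE(v,\varphi_2)\ge0$, and $J(\delta v)\le1$ for $x\in B$ and $y\notin B$. Hence
\begin{equation*}
-\iint_{B\times B}J(\delta v)\delta\varphi_2\d\nu\le C\int\varphi_2\le C\lambda^q\int\varphi_1.
\end{equation*}
Lemma~\ref{lem-algebra} now yields
\begin{equation*}
(C_*-C)\lambda^q\int\eta^pw\le C\iint_{B\times B}|\delta\eta|^pP_w\d\nu.
\end{equation*}
Since $P_{w/\lambda}=\lambda^{-1-q}P_w$, the function $w/\lambda$ satisfies \eqref{eq-absorb} if $C_*$ is large. Lemma~\ref{lem-deadcore} completes the proof.
\end{proof}

\section{Sharp modulus of continuity}\label{sec-modulus}

In this section we prove Theorem~\ref{thm-main} and Corollaries~\ref{cor-exponent} and~\ref{cor-BHP}. We start with a lower bound. It uses the familiar fact that truncating a nonlocal supersolution produces a positive source; compare \cite{CCV11,Coz17,IMS20}.

\begin{lemma}\label{lem-lower}
Let $0\in\overline\Omega$ and $D=\Omega\cap B_R$. Let $u\in\V(D)$ satisfy $\cL u\ge0$ in $D$ and $u\ge0$ in $\R^n$. Then
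\begin{equation}\label{eq-lower}
u\ge cR^{-\gamma}\cM(u;R)\,\tau\quad\text{in }\R^n.
\end{equation}
Moreover, there are constants $t_0,c_0>0$ such that, if $R=\cM(u;R)=1$ and $0<t\le t_0$, then
\begin{equation}\label{eq-gain}
\cE(\min\{u,t\},\varphi)\ge c_0\int\varphi\quad\text{for all nonnegative }\varphi\in\V_0(D)\text{ vanishing on }\{u\ge t\}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $R=\cM(u;1)=1$. Choose $t_0$ so that $(2t_0)^{p-1}\int(1+|y|)^{-n-sp}\d y\le1/2$. Then $\int_{\{u>2t\}}u^{p-1}(1+|y|)^{-n-sp}\d y\ge1/2$. The difference $\cE(\min\{u,t\},\varphi)-\cE(u,\varphi)$ equals
\begin{equation*}
2\int\varphi(x)\int_{\{u>t\}}\big(J(u(y)-u(x))-J(t-u(x))\big)k(x,y)\d y\d x.
\end{equation*}
The expression in parentheses is nonnegative, and by \eqref{eq-J} it is $\gtrsim u(y)^{p-1}$ if $u(y)>2t$ and $u(x)<t$. Since $k(x,y)\gtrsim(1+|y|)^{-n-sp}$, we obtain \eqref{eq-gain}.

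Choose $\kappa>0$ with $\kappa\tau\le t_0$ and $\kappa^{p-1}<c_0$, and let $\varphi=(\kappa\tau-\min\{u,t_0\})_+$. By the monotonicity of $J$ and \eqref{eq-gain},
\begin{equation*}
0\le\cE(\kappa\tau,\varphi)-\cE(\min\{u,t_0\},\varphi)\le(\kappa^{p-1}-c_0)\int\varphi.
\end{equation*}
Thus $\varphi=0$, which gives \eqref{eq-lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}\textup{(a)}]
Let $x_0=0$ and $R=1$. Put $a_i=a(r_i)$, $d_i=l_{i-1}-l_i$, and $N_i=r_i^{-sp}a_i^{p-1}$. For a large constant $C_0$, define
\begin{equation*}
m_0=C_0\big(\cM(u_+;1)+F^{1/(p-1)}\big),\qquad m_j^q=m_0^q+C_0^q\sum_{i=1}^j(d_i/a_i)^q.
\end{equation*}
The constants $c$ and $C$ in this proof do not depend on $C_0$. If $m_0=0$, then $u\le0$ and there is nothing to prove. Otherwise we show by induction that
\begin{equation}\label{eq-claim}
u\le l_j+m_j\tau\quad\text{in }B_{r_{j+1}}.
\end{equation}
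Fix $j$ and write $m=m_j$. We apply Proposition~\ref{prop-comp} to $u-l_j$ and $v=m\tau$, with $F'=m^{p-1}$. The ball is $B=B_{1/2}$ if $j=0$, and $B=B_{r_j}$ if $j\ge1$. Let $x\in\frac34B$ satisfy $u(x)>l_j+m\tau(x)$, and put $t=m\tau(x)$. The integrand in $\Gamma(x)$ obeys
\begin{equation}\label{eq-I}
J(\delta u)-J(\delta v)\ge I(y)\coloneqq J(m\tau(y)-t)-J(u(y)-l_j-t).
\end{equation}

\emph{Step 1: distant interactions and the case $j=0$.} Let $E=\R^n\setminus(B\cup B_{1/4})$. Since $u-l_j\le m\tau+u_+$ and $\tau\lesssim1$, \eqref{eq-J} gives $I\ge-Cu_+^q(m+u_+)^{p-1-q}$. For $y\in E$ we have $k(x,y)\lesssim(1+|y|)^{-n-sp}$. As $\cM(u_+;1)\le m/C_0$, H\"older's inequality shows that, for large $C_0$,
\begin{equation}\label{eq-far}
m^{p-1}-F+2\int_EI(y)k(x,y)\d y\ge(1-CC_0^{-q})m^{p-1}\ge\tfrac12m^{p-1}.
\end{equation}
For $j=0$ this means that $\Gamma(x)\ge m^{p-1}/2$. By Lemmas~\ref{lem-bdd} and~\ref{lem-torsion} we can take $\lambda=Cm/C_0$ and $K=Cm$. So Proposition~\ref{prop-comp} applies if $C_0$ is large, and \eqref{eq-claim} holds for $j=0$.

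\emph{Step 2: setup for $j\ge1$.} Assume \eqref{eq-claim} for all smaller indices. We may suppose that $d_j>0$, since otherwise \eqref{eq-claim} follows from the previous case. Let $\varepsilon_h=(d_h/(ma_h))^q$ for $1\le h\le j$. For $1\le i\le j$,
\begin{equation}\label{eq-eps}
1-\frac{m_{i-1}}{m}\ge1-\Big(\frac{m_{i-1}}{m}\Big)^q=C_0^q\sum_{h=i}^j\varepsilon_h,\qquad\text{and so}\quad C_0^q\sum_{h=1}^j\varepsilon_h\le1.
\end{equation}
In $B$ we have $u-l_j-m\tau\le d_j-(m-m_{j-1})\tau$, and $m-m_{j-1}\ge C_0d_j/a_j$ because $q\le1$. Hence
\begin{equation}\label{eq-taux}
\tau(x)\le a_j/C_0,
\end{equation}
and we can take $\lambda=d_j$ and $K=Cma_j\ge\lambda$. It therefore suffices to show that $\Gamma(x)$ exceeds a sufficiently large multiple of $m^{p-1}\varepsilon_jN_j$.

It remains to estimate the integrals over $A_i=B_{r_i}\setminus B_{r_{i+1}}$ for $1\le i<j$, where $k(x,y)\eqsim|y|^{-n-sp}$. On $A_i$, the induction hypothesis gives $u-l_j\le m_{i-1}\tau+D_i$ with $D_i=\sum_{h=i}^jd_h$. Thus $I\ge I_i^+-I_i^-$ on $A_i$, where
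\begin{equation*}
I_i^+=J(m\tau-t)-J(m_{i-1}\tau-t)\ge0,\qquad I_i^-=J(m_{i-1}\tau-t+D_i)-J(m_{i-1}\tau-t)\ge0.
\end{equation*}

\emph{Step 3: the positive terms.} If $\tau(y)\ge2a_j/C_0$, then $t\le m\tau(y)/2$ by \eqref{eq-taux}. In that case \eqref{eq-J} gives $I_i^+(y)\gtrsim(1-m_{i-1}/m)(m\tau(y))^{p-1}$. Let
\begin{equation*}
n_i=\int_{A_i\cap\{\tau\ge2a_j/C_0\}}\frac{\tau(y)^{p-1}}{|y|^{n+sp}}\d y.
\end{equation*}
Using \eqref{eq-eps} and exchanging the order of summation, we find
\begin{equation*}
\tfrac12m^{p-1}+2\sum_{i=1}^{j-1}\int_{A_i}I_i^+k\d y\gtrsim C_0^qm^{p-1}\sum_{h=1}^j\varepsilon_h\Big(1+\sum_{i=1}^{h-1}n_i\Big).
\end{equation*}
By Lemma~\ref{lem-torsion}, and since $a_j\lesssim a_h$,
\begin{equation*}
N_h\lesssim1+\sum_{i=1}^{h-1}\big(n_i+r_i^{-sp}(a_j/C_0)^{p-1}\big)\lesssim1+\sum_{i=1}^{h-1}n_i+C_0^{1-p}N_h.
\end{equation*}
The last term can be absorbed for large $C_0$. Therefore
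\begin{equation}\label{eq-plus}
\tfrac12m^{p-1}+2\sum_{i=1}^{j-1}\int_{A_i}I_i^+k\d y\ge cC_0^qm^{p-1}\sum_{h=1}^j\varepsilon_hN_h.
\end{equation}

\emph{Step 4: the negative terms.} By \eqref{eq-eps} and Lemma~\ref{lem-torsion}(b),
\begin{equation*}
D_i^q\le\sum_{h=i}^jd_h^q=m^q\sum_{h=i}^j\varepsilon_ha_h^q\lesssim(ma_i)^q.
\end{equation*}
Also $m\tau+t\lesssim ma_i$ on $A_i$. Hence \eqref{eq-J} gives $I_i^-\lesssim m^{p-1}a_i^{p-1-q}\sum_{h=i}^j\varepsilon_ha_h^q$ on $A_i$. For $i\le h$ we have $a_i\le(r_i/r_h)^\gamma a_h$, and consequently
\begin{equation*}
r_i^{-sp}a_i^{p-1-q}a_h^q\le(r_h/r_i)^{\gamma q}N_h.
\end{equation*}
Summing the geometric series in $i$, we get
\begin{equation}\label{eq-minus}
2\sum_{i=1}^{j-1}\int_{A_i}I_i^-k\d y\le Cm^{p-1}\sum_{h=1}^j\varepsilon_hN_h.
\end{equation}
From \eqref{eq-I}, \eqref{eq-far}, \eqref{eq-plus}, and \eqref{eq-minus} we conclude that $\Gamma(x)\ge(cC_0^q-C)m^{p-1}\varepsilon_jN_j$ for large $C_0$. Fixing $C_0$ large enough, independently of $j$, we obtain \eqref{eq-claim} from Proposition~\ref{prop-comp}.
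\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}\textup{(b)}]
Let $x_0=0$, and let $\tau_\rho$ be the torsion function of $\Omega\cap B_\rho$. By comparison, $u\ge0$. Lemma~\ref{lem-lower} gives $u\gtrsim\rho^{-\gamma}\cM(u;\rho)\tau_\rho$. Part (a), applied to $\tau$ in $B_\rho$ with $F=1$ and $l_j=0$, gives $\tau\lesssim\rho^{-\gamma}a(\rho)\tau_\rho$ in $B_{\rho/4}$. So it suffices to prove that $\cM(u;\rho)\gtrsim l\coloneqq\omega(\rho)$, and we may assume that $l>0$.

Let $v=(1-u/l)_+$ and $\zeta(y)=\min\{1,(|y|/\rho-1)_+\}$. Since $g\ge l$ outside $B_\rho$, we have $0\le\zeta^pv\le(g-u)_+/l$, and hence $\zeta^pv\in\V_0(D)$. By \eqref{eq-pos}, $\cE(v,\zeta^pv)\le0$. Then \eqref{eq-cacc} yields $[\zeta v]^p\lesssim[\zeta]^p\lesssim\rho^{n-sp}$. As $sp<n$, the Sobolev inequality in $\R^n$ gives $|\{\zeta v>1/2\}|\lesssim\rho^n$. Thus $u\ge l/2$ on half of a ball $B_{C\rho}$, and $\cM(u;\rho)\gtrsim l$ by \eqref{eq-M}.
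\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor-exponent} and~\ref{cor-BHP}]
Corollary~\ref{cor-BHP} is \eqref{eq-lower} together with \eqref{eq-main} for $j=0$ and $F=l_i=0$. For Corollary~\ref{cor-exponent}, let $R=1$ and $g(x_0)=0$, and apply \eqref{eq-main} to $\pm u$ with $l_i=Lr_i^\alpha$. Since $\tau\lesssim a(r_j)\le K(r_j/r_i)^\beta a(r_i)$ in $B_{r_j}(x_0)$ for $i\le j$, we get
\begin{equation*}
|u|\le Lr_j^\alpha+CKr_j^\beta\Big(\cM(u;x_0,1)^q+(4^\alpha L)^q\sum_{i=1}^jr_i^{(\alpha-\beta)q}\Big)^{1/q}\quad\text{in }B_{r_{j+1}}(x_0).
\end{equation*}
The three cases follow by evaluating the sum.
\end{proof}

\begin{remark}\label{rem-q}
One cannot replace $q$ in \eqref{eq-main} by any $\tilde q>p-1$. Take $R=1$, $x_0=0$, $\Omega=B_{r_{j+2}}(r_{j+2}e_1)$, and the solution with exterior datum $\min\{|y|,1\}^\gamma$. With $l_i=r_i^\gamma\le a(r_i)$, the modified estimate would give $u\le r_j^\gamma+Cj^{1/\tilde q}\tau$ in $\Omega$. But $\cM(u;r_j)^{p-1}\gtrsim jr_j^{sp}$, so Lemma~\ref{lem-lower} in $B_{r_j}$ gives $u\gtrsim j^{1/(p-1)}\tau$. Since $\Omega$ is a ball, $\esssup\tau\gtrsim r_j^\gamma$, and we reach a contradiction as $j\to\infty$.
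\end{remark}

\section{Two-sided Wiener estimate}\label{sec-wiener}

In this section we prove Theorem~\ref{thm-wiener} and \eqref{eq-profile}. Until the end of the proof of Proposition~\ref{prop-mean}, the center is $0\in\overline\Omega$, and we write $\Theta=\Theta_0$ and $\cW=\cW_0$. Fix $\beta\in(0,p-1)$ so small that
\begin{equation*}
p_0\coloneqq(1+\beta)(p-1)<p_1\coloneqq(p-1-\beta)\chi,
\end{equation*}
and put $Q(f,r)=(\fint_{B_r}f_+^{p_0})^{1/p_0}+\Tail(f_+;r)$. The first two lemmas concern subsolutions about which nothing is assumed on $\R^n\setminus\Omega$ except an upper bound.

\begin{lemma}\label{lem-higher}
If $f\in\V(\Omega\cap B_r)$ satisfies $\cL f\le0$ in $\Omega\cap B_r$ and $f\le1$ in $\R^n$, then
\begin{equation*}
\Big(\fint_{B_{r/2}}f_+^{p_1}\Big)^{1/p_1}\lesssim Q(f,r)+\Theta(r).
\end{equation*}
\end{lemma}

\begin{proof}
Let $r=1$ and $d>Q(f,1)+\Theta(1)$. We must show that $z=f_+/d$ satisfies $\int_{B_{1/2}}z^{p_1}\lesssim1$, and we may assume that $d<1$. Take $\psi$ as in \eqref{eq-psi} and a fixed cutoff $\eta$ that equals $1$ in $B_{1/2}$ and is supported in $B_{3/4}$. Then $\zeta=\eta(1-\psi)$ has compact support in $\Omega\cap B_1$. Let
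\begin{equation*}
G=1-(1+z)^{-\beta}+dz\in[0,2].
\end{equation*}
By \eqref{eq-pos}, $\cE(z,\zeta^pG)\le0$.

Let $x,y\in B_1$ with $b\coloneqq\delta z\ge0$, and let $Z=\max\{\zeta(x),\zeta(y)\}$. Then $\delta G\ge\beta b(1+z(x))^{-1-\beta}+db$ and $|\delta\zeta|\le|\delta\eta|+|\delta\psi|$. We use \eqref{eq-product} and Young's inequality. The term containing $\delta\eta$ is absorbed by the first part of $\delta G$, and the term containing $\delta\psi$ by the second. This gives
\begin{equation*}
b^{p-1}\delta(\zeta^pG)\ge\tfrac12Z^pb^{p-1}\delta G-C(1+z(x))^{p_0}|\delta\eta|^p-Cd^{1-p}|\delta\psi|^p.
\end{equation*}
The pairs with a point outside $B_1$ contribute at least $-C\Tail(z;1)^{p-1}\ge-C$ to $\cE(z,\zeta^pG)$. Moreover, $\int_{B_1}(1+z)^{p_0}\lesssim1$ and $d^{1-p}[\psi]^p\lesssim1$. Hence
\begin{equation*}
\iint_{B_1\times B_1}Z^p|\delta z|^{p-1}|\delta G|\d\nu\lesssim1.
\end{equation*}

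Let $U=(1+z)^{(p-1-\beta)/p}$. As functions of $z$, we have $(U')^p\lesssim G'$, so H\"older's inequality gives $|\delta U|^p\lesssim|\delta z|^{p-1}|\delta G|$. In addition, $U^p\le(1+z)^{p_0}$ and $U^p\le(2/d)^{p-1}$. It follows that
\begin{equation*}
[\zeta U]^p\lesssim\iint_{B_1\times B_1}Z^p|\delta U|^p\d\nu+\int_{B_1}U^p+d^{1-p}[\psi]^p\lesssim1.
\end{equation*}
In $B_{1/2}$ we have $U=\zeta U+\psi U$. By the Sobolev inequality,
\begin{equation*}
\|U\|_{L^{p\chi}(B_{1/2})}^p\lesssim[\zeta U]^p+d^{1-p}[\psi]^p\lesssim1.
\end{equation*}
Since $U^{p\chi}=(1+z)^{p_1}$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem-KM}
If $f\in\V(\Omega\cap B_\rho)$ satisfies $\cL f\le0$ in $\Omega\cap B_\rho$ and $f\le1$ in $\R^n$, then
\begin{equation*}
\cM(f_+;r)\lesssim Q(f,\rho)+\cW(r,2\rho)\quad\text{for }0<r\le\rho.
\end{equation*}
\end{lemma}

\begin{proof}
For constants $\sigma\in(0,1/2)$ and $N\ge1$ to be chosen, let $\rho_j=\sigma^j\rho$, $l_0=0$, and
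\begin{equation*}
Q_j=Q(f-l_j,\rho_j),\qquad d_j=Q_j+\Theta(\rho_j),\qquad l_{j+1}=l_j+Nd_j.
\end{equation*}
If $d_j>0$, then $(f-l_{j+1})_+^{p_0}\le(Nd_j)^{p_0-p_1}(f-l_j)_+^{p_1}$. Lemma~\ref{lem-higher} for $f-l_j$ therefore gives
\begin{equation*}
\Big(\fint_{B_{\rho_j/2}}(f-l_{j+1})_+^{p_0}\Big)^{1/p_0}\lesssim N^{1-p_1/p_0}d_j,
\end{equation*}
which also holds if $d_j=0$. Splitting the tail at $|y|=\rho_j/2$ and using $p_0>p-1$, we obtain
\begin{equation*}
Q_{j+1}\le\big(C_\sigma N^{1-p_1/p_0}+C\sigma^\gamma\big)d_j\le\tfrac12\big(Q_j+\Theta(\rho_j)\big)
\end{equation*}
if we choose first $\sigma$ small and then $N$ large. Summation gives $\sum_{j\le i}Q_j\le2Q_0+\sum_{j<i}\Theta(\rho_j)$ for every $i$. For the index $i$ with $\rho_{i+1}<r\le\rho_i$, we conclude that
\begin{equation*}
\cM(f_+;r)\lesssim\cM(f_+;\rho_i)\lesssim l_i+Q_i\lesssim Q_0+\sum_{j<i}\Theta(\rho_j)\lesssim Q_0+\cW(r,2\rho).\qedhere
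\end{equation*}
\end{proof}

The next lemma supplies the smallness needed to start this iteration.

\begin{lemma}\label{lem-start}
Let $u\in\V(\Omega\cap B_1)$ satisfy $\cL u\ge0$ in $\Omega\cap B_1$, $u\ge0$ in $\R^n$, and $\cM(u;1)=1$. For $0<t\le t_0$,
\begin{equation*}
|B_1\setminus\Omega|+\int_{B_{1/2}}(1-u/t)_+\d x\lesssim t^{p-1}+\Theta(1)^{p-1}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $v=(1-u/t)_+$ and $\Theta(1)<d<\Theta_*+1$, and take $\psi$ and $\zeta$ as in the proof of Lemma~\ref{lem-higher}. Since $\min\{u,t\}=t(1-v)$, \eqref{eq-gain} and \eqref{eq-cacc} give
\begin{equation*}
c_0\int\zeta^pv\le-t^{p-1}\cE(v,\zeta^pv)\lesssim t^{p-1}[\zeta]^p\lesssim t^{p-1}.
\end{equation*}
Also $|B_1\setminus\Omega|\le\int\psi^p\lesssim d^{p-1}$, and $v\lesssim\zeta^pv+\psi^p$ in $B_{1/2}$. Let $d\to\Theta(1)$.
\end{proof}

\begin{proposition}\label{prop-mean}
If $u\in\V(\Omega\cap B_R)$ satisfies $\cL u\ge0$ in $\Omega\cap B_R$ and $u\ge0$ in $\R^n$, then
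\begin{equation*}
\cM(u;r)\ge c\exp(-C\cW(r,R))\,\cM(u;R)\quad\text{for }0<r\le R.
\end{equation*}
\end{proposition}

\begin{proof}
It suffices to find constants $\varepsilon,c_1\in(0,1)$ such that
\begin{equation}\label{eq-block}
\cW(r,R)\le\varepsilon\quad\Longrightarrow\quad\cM(u;r)\ge c_1\cM(u;R).
\end{equation}
Indeed, any interval $[r,R]$ splits into at most $1+\cW(r,R)/\varepsilon$ intervals on which the Wiener integral is at most $\varepsilon$, and we apply \eqref{eq-block} to each of them.

To prove \eqref{eq-block}, let $R=2$ and $\cM(u;1)=1$, and let $\rho\in(0,1/2)$ be a constant to be chosen. If $r\ge\rho$, the conclusion follows from \eqref{eq-M}. If $r<\rho$, then $\Theta(1)\lesssim\cW(1,2)\le\varepsilon$. Let $f=1-u/t$ with $0<t\le t_0$, and let $\kappa=1/\max\{1,p_0\}$. Since $f_+\le1$, Lemmas~\ref{lem-KM} and~\ref{lem-start} give
\begin{equation*}
\cM(f_+;r)\lesssim Q(f,\rho)+\varepsilon\le C_\rho(t^{p-1}+\varepsilon^{p-1})^\kappa+C\rho^\gamma+\varepsilon.
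\end{equation*}
Choose first $\rho$, and then $t$ and $\varepsilon$, so small that this forces $f\le1/2$ on half of $B_r$. There $u\ge t/2$, and so $\cM(u;r)\gtrsim t$.
\end{proof}

Before turning to Theorem~\ref{thm-wiener}, we restate the upper bound of \cite{KLW26}. Let $x_1\in\partial\Omega$ and $\rho>0$. Let $h$ be the solution from Theorem~\ref{thm-KLW} in $\Omega\cap B_\rho(x_1)$, with $0\le\psi_0\le1$ and $\psi_0=1$ on $B_{3\rho}(x_1)\setminus B_{2\rho}(x_1)$. Then $0\le h\le1$ and $\cM(h;x_1,\rho)\eqsim1$. If $\tau_\rho$ is the torsion function of $\Omega\cap B_\rho(x_1)$, Corollary~\ref{cor-BHP} gives
\begin{equation}\label{eq-h}
h\eqsim\rho^{-\gamma}\tau_\rho\quad\text{in }B_{\rho/4}(x_1).
\end{equation}
Suppose that $\cL u\le F$ in $\Omega\cap B_\rho(x_1)$, where $F\ge0$, and that $u\le0$ weakly on $B_\rho(x_1)\setminus\Omega$. Combining \eqref{eq-main} for $l_j=0$ with \eqref{eq-h} and Theorem~\ref{thm-KLW}, we obtain
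\begin{equation}\label{eq-upper}
\esssup_{B_r(x_1)}u_+\lesssim\big(\cM(u_+;x_1,\rho)+F^{1/(p-1)}\rho^\gamma\big)\exp(-c\cW_{x_1}(r,\rho))\quad\text{for }0<r<\rho/4.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm-wiener}]
(a) Apply Proposition~\ref{prop-mean} in $B_{R/2}(x)$, and note that $\cM(u;x,R/2)\eqsim\cM(u;x_0,R)$. As $r\to0$, the quantity $\cM(u;x,r)$ tends to a fixed multiple of $u(x)$, because $x$ is a Lebesgue point.

(b) Let $d=\dist(x,\partial\Omega)$, so that $\Theta_x(t)=0$ for $t<d$. If $d\ge R/64$, then $\cW_x(0,R)\lesssim1$, and the claim follows from Lemma~\ref{lem-bdd}. Otherwise, choose $x_1\in\partial\Omega$ with $|x-x_1|=d$, and let $\rho=R/4$. By \eqref{eq-Theta}, $\Theta_x(t)\lesssim\Theta_{x_1}(2t)$ for $t\ge d$. Hence $\cW_x(0,R)\lesssim1+\cW_{x_1}(2d,\rho)$, and \eqref{eq-upper} with $r=2d$ gives the claim.
\end{proof}

\begin{proof}[Proof of \eqref{eq-profile}]
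Let $x_0=0$ and $W=\cW_0(r,\rho)$. By \eqref{eq-upper} and Lemma~\ref{lem-torsion}(a), we have $\tau\lesssim a(\rho)\exp(-c\cW_0(t,\rho))$ in $B_t$ for all $t\le\rho$. Decrease $c$ so that $c\Theta_*\le\gamma/2$. Then
\begin{equation*}
\tau(y)\lesssim a(\rho)e^{-cW}(1+|y|/r)^{\gamma/2}\quad\text{for }y\in B_\rho.
\end{equation*}
Integration gives $a(r)\lesssim a(\rho)e^{-cW}+(r/\rho)^\gamma a(\rho)\lesssim a(\rho)e^{-cW}$.

For the lower bound, Proposition~\ref{prop-mean} gives $\cM(\tau;r)\gtrsim e^{-CW}\cM(\tau;\rho)$. We also apply it to the function $h$ in \eqref{eq-h}, with $x_1=0$. Since $\tau_\rho\le\tau$ and $h\le1$,
\begin{equation*}
e^{-CW}\lesssim\cM(h;r)\lesssim\rho^{-\gamma}\cM(\tau;r)+(r/\rho)^\gamma=\rho^{-\gamma}a(r).
\end{equation*}
Together, these two bounds give $a(r)\gtrsim e^{-CW}a(\rho)$.
\end{proof}

\section{H\"older regular boundary points}\label{sec-holder}

We now prove Theorem~\ref{thm-holder} and Corollary~\ref{cor-global}. The constant $C'$ in this section may also depend on $\Omega$, $R$, and the functions involved.

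\begin{proof}[Proof of Theorem~\ref{thm-holder}]
Let $x_0=0$, and denote the lower limit in \eqref{eq-Mazya} by $\theta_*$.

(a)$\Rightarrow$(b). Let $g(0)=0$. By \eqref{eq-profile}, $r^\gamma\le a(r)\le C'r^{\beta_0}$ for $r\le R$, with $\beta_0=c\theta_*/2$. In particular $\beta_0\le\gamma$. Given $j\ge1$, let $i=\lceil j\beta_0/(\alpha+\gamma)\rceil\le j$. Apply \eqref{eq-main} to $\pm u$, with $l_h=LR^\alpha$ for $h<i$ and $l_h=Lr_i^\alpha$ for $h\ge i$. This gives
\begin{equation*}
|u|\le C'\big(r_i^\alpha+r_j^{\beta_0}r_i^{-\gamma}\big)\le C'r_j^{\alpha\beta_0/(\alpha+\gamma)}\quad\text{in }B_{r_{j+1}}.
\end{equation*}

(b)$\Rightarrow$(c). Take the function $h$ in \eqref{eq-h}, which has exterior modulus zero.

(c)$\Rightarrow$(a). By Lemma~\ref{lem-start} and scaling, there are constants $\varepsilon_1,c>0$ such that, for $\rho\le R$,
\begin{equation*}
\Theta_0(\rho)\le\varepsilon_1\quad\Longrightarrow\quad\esssup_{\Omega\cap B_\rho}u\ge c\,\cM(u;\rho).
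\end{equation*}
Let $S=\{\rho\in(0,R]:\Theta_0(\rho)\le\varepsilon_1\}\cup\{R\}$. Since $\cM(u;R)>0$, Proposition~\ref{prop-mean} and the hypothesis on $u$ show that
\begin{equation*}
\cW_0(\rho,R)\ge(\beta/C)\log(R/\rho)-C'\quad\text{for }\rho\in S.
\end{equation*}
By continuity, this also holds at positive limit points of $S$. For any $r\in(0,R)$, let $\rho=\inf(S\cap[r,R])$. Then $\Theta_0>\varepsilon_1$ on $(r,\rho)$, and so
\begin{equation*}
\cW_0(r,R)\ge\varepsilon_1\log(\rho/r)+(\beta/C)\log(R/\rho)-C'.
\end{equation*}
Therefore $\theta_*\ge\min\{\varepsilon_1,\beta/C\}>0$.
\end{proof}

\begin{remark}
The proof shows that if $\theta_*<\varepsilon_1$, then no nontrivial nonnegative solution decays with an exponent larger than $C\theta_*$. Hence the linear dependence of the H\"older exponent on the capacity density in \cite[Theorem~1.2]{KLW26} has the correct order.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor-global}]
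(a)$\Rightarrow$(b). Let $g$ have H\"older exponent $\alpha$ and constant $L$. By comparison, $u$ is bounded. For $x\in\Omega$ and $\rho\le1$, apply Theorem~\ref{thm-wiener}(b) in $B_\rho(x)$ to $\pm(u-g(x))-L\rho^\alpha$. This gives
\begin{equation*}
|u(x)-g(x)|\le L\rho^\alpha+C'\exp(-c\cW_x(0,\rho))\le L\rho^\alpha+C'd(x)^{c\theta}\rho^{-c\Theta_*}.
\end{equation*}
Taking for $\rho$ a small power of $\min\{d(x),1\}$, we obtain $|u-g|\le C'd^\beta$ in $\R^n$ for some $\beta>0$. This controls $|u(x)-u(y)|$ by a power of $|x-y|\le1$ when $d(x),d(y)\le2|x-y|^{1/2}$. In the remaining case, the interior H\"older estimate does so.

(b)$\Rightarrow$(a). Choose $x_0\in\Omega$ and $R\ge1$ with $\Omega\subset B_{R/2}(x_0)$. Let $g\in C_c^\infty(\R^n\setminus\overline{B_R(x_0)})$ be nonnegative and nonzero. Then $0\le u\le C'd^\beta$ in $\Omega$ for some $\beta>0$, and (a) follows from Theorem~\ref{thm-wiener}(a).
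\end{proof}

In the following examples we assume that $sp\le n$. We use that, by the capacity estimate for balls in \cite[Lemma~2.17]{KLL23},
\begin{equation}\label{eq-ball}
\Theta_0(\rho)\lesssim\frac1{\log(\rho/r)}\quad\text{if }\overline{B_\rho}\setminus\Omega\subset\overline{B_r}\text{ and }r\le\rho/2.
\end{equation}

\begin{example}[H\"older regularity without capacity density]\label{ex-noCDC}
Let the complement of $\Omega$ consist of the origin and the shells $\{e^{-2\cdot4^j}\le|y|\le e^{-4^j}\}$, $j\ge1$. By the Poincar\'e inequality, $\Theta_0(\rho)\gtrsim1$ for $2e^{-2\cdot4^j}\le\rho\le e^{-4^j}$. So \eqref{eq-Mazya} holds, and the origin is H\"older regular. However, $\Theta_0(e^{-2\cdot4^j}/2)\to0$ by \eqref{eq-ball}.
\end{example}

\begin{example}[Failure for second-order equations]\label{ex-local}
Let $\rho_j=e^{-j^2}$, and let the complement of $\Omega$ consist of the origin and the shells $\{\rho_j/2\le|y|\le\rho_j\}$, $j\ge1$. By \eqref{eq-ball}, $\cW_0(\rho_{j+1},\rho_j)\lesssim\log(j+1)$. Thus $\cW_0(\rho_j,1)=o(\log(1/\rho_j))$, and the origin is not H\"older regular for $\cL$.

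The same computation shows that \eqref{eq-Mazya} fails for the classical $p$-capacity when $p\le n$. Yet a $p$-harmonic function with boundary values satisfying $|g-g(0)|\le L|y|^\alpha$ obeys, by the maximum principle,
\begin{equation*}
|u(y)-g(0)|\le L\rho_j^\alpha\le L|y|^{\alpha/4}\quad\text{for }\rho_{j+1}<|y|<\rho_j/2.
\end{equation*}
So the origin is H\"older regular for the $p$-Laplacian, and Theorem~\ref{thm-holder} has no local counterpart.
\end{example}

\end{document}
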